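\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\zo}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\tilde{O}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Bias}{\mathrm{Bias}}
\newcommand{\exc}{\mathrm{ex}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\norm}[1]{\left\| #1 \right\|}

\title{Pseudorandomness for Width 3 Branching Programs\\ Below the Log-Squared Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct an explicit pseudorandom generator for oblivious, read-once branching programs of width $3$ that read their $n$ input bits in an unknown order. For error $\eps$, its seed length is
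$$O\left(\frac{\log(n/\eps)\cdot\log(1/\eps)}{\log\log(1/\eps)}+\log n\cdot(\log\log n)^3\right).$$
The best earlier bounds were $\tO(\log(n/\eps))+\poly(1/\eps)\cdot\log n$, due to Meka, Reingold, and Tal (STOC '19), and $O(\log(n/\eps)\log n\log\log n)$, due to Forbes and Kelley (FOCS '18). For $\eps=1/\poly(n)$ our seed length is $O(\log^2 n/\log\log n)$. In this regime no bound of $o(\log^2 n)$ was known, even for width-$3$ permutation programs that read their input in a known order. By a reduction of Doron and Hoza, we also obtain a hitting set generator for ordered width-$4$ programs with seed length $o(\log^2 n)$. The main new ingredient is a proof that a permutation program under suitable pseudorandom restrictions has a short description by the time it becomes simple. This allows one random source to be reused at every scale.
\end{abstract}

\section{Introduction}

\subsection{Pseudorandom Generators for Small Width}

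A read-once branching program of width $w$ scans $n$ bits while remembering one of $w$ states. A pseudorandom generator with error $\eps$ stretches a short seed to $n$ bits so that the acceptance probability of every such program changes by at most $\eps$. Seed length $O(\log(n/\eps))$ is possible for constant width, and finding an explicit generator that achieves it is a central problem in pseudorandomness.\footnote{A proof that $\mathrm{L}=\mathrm{BPL}$ was recently announced \cite{OpenAI}. It does not proceed by constructing such a generator; see the discussion in \cite{CDG}.} The benchmark is Nisan's generator \cite{Nisan}, with seed length $O(\log n\cdot\log(n/\eps))$. It is designed for \emph{ordered} programs, which read $x_1,\dots,x_n$ in that order. An \emph{unordered} program reads the bits in a fixed order that the generator does not know.

Width $3$ is the first case that small-bias distributions do not settle. Steinke, Vadhan, and Wan \cite{SVW} fooled unordered width-$3$ programs with seed length $O(\log^3 n\log\log n)$, by bounding their Fourier growth and applying iterated pseudorandom restrictions \cite{AW,GMRTV}. Chattopadhyay, Hatami, Reingold, and Tal \cite{CHRT} extended the Fourier bound to every constant width. Forbes and Kelley \cite{FK} used it to reach seed length $O(\log(n/\eps)\log n\log\log n)$. For width $3$, Meka, Reingold, and Tal \cite{MRT} obtained
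$$\tO(\log(n/\eps))+\poly(1/\eps)\cdot\log n\quad\text{(unordered)},\qquad \tO(\log(n/\eps))+O(\log n\cdot\log(1/\eps))\quad\text{(ordered)}.$$
Their unordered bound is thus better than that of \cite{FK} only when $\eps\ge1/\poly\log n$. At $\eps=1/n$, none of these results improves on Nisan's $O(\log^2 n)$. Shorter seeds are known there for \emph{weighted} generators \cite{CHLTW}, a relaxation in which seeds carry signed weights.

We improve the dependence on $\eps$ in both the ordered and the unordered setting.

\begin{theorem}[Main Result]\label{thm:main}
For all $n\ge4$ and $0<\eps\le1/4$, there is an explicit pseudorandom generator with error $\eps$ for oblivious, read-once, unordered branching programs of width $3$ and length $n$, with seed length
$$O\left(\frac{\log(n/\eps)\cdot\log(1/\eps)}{\log\log(1/\eps)}+\log n\cdot(\log\log n)^3\right).$$
In particular, the seed length is $O(\log^2 n/\log\log n)$ when $\eps=1/\poly(n)$.
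\end{theorem}

Here \emph{explicit} means computable in time $\poly(n,\log(1/\eps))$. Compared with the unordered generator of \cite{MRT}, the dependence on $1/\eps$ is exponentially better. For example, at $\eps=2^{-\sqrt{\log n}}$ the best known seed length drops from $\tO(\log^2 n)$ to $o(\log^{3/2}n)$. The generator of \cite{FK} remains better when $\eps$ is far below $1/\poly(n)$.

Doron and Hoza \cite{DH} showed that low-error generators for width $3$ give hitting sets for width $4$, and noted that no seed length $o(\log^2 n)$ was known for the latter. Their reduction now gives one.

\begin{corollary}\label{cor:hsg}
There is an explicit generator with seed length $O(\log^2 n/\log\log n+\log n\cdot\log(1/\eps))$ whose image contains an accepted input of every ordered width-$4$ program that accepts more than an $\eps$ fraction of $\zo^n$.
\end{corollary}

\subsection{Permutation Programs with Small Error}

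The obstacle to Theorem \ref{thm:main} is already present in \emph{permutation} programs, where every transition permutes the states. For constant width, the best seed lengths are $O(\log n\cdot\log(1/\eps))$ in the ordered case \cite{KNP,De,Steinke,CDG} and $O(\log(n/\eps)\cdot\log(\eps^{-1}\log n))$ in the unordered case \cite{CHHL}. Better dependence on $\eps$ is known for products over abelian groups \cite{LRTV,MZ,GKM} and over $p$-groups \cite{LV}. Lee and Viola \cite{LV} single out the symmetric group $S_3$, that is, width-$3$ permutation programs, as a case in which no improvement was known. Most of our work goes into this case.

\begin{theorem}[Few Non-Permutation Layers]\label{thm:few}
For every integer $k\ge\max\{2,(\log\log n)^3\}$, there is an explicit generator with seed length $O((k+\log n)\cdot k/\log k)$ and error $2^{-k}$ for unordered width-$3$ programs of length $n$ with at most $10k$ non-permutation layers.
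\end{theorem}

\subsection{Techniques}

Let $k\approx\log(1/\eps)$. A width-$3$ permutation program splits into \emph{blocks}, each of which acts through the parity of its input bits. We call the boundaries between blocks \emph{breaks}. A program with few breaks is a function of few parities, so small bias fools it. A program with many breaks has a nearly uniform final state, and the generator only has to reproduce that. It suffices to give random values to a sparse set of coordinates, chosen so that somewhat more than $k$ breaks remain when the other coordinates are fixed. The right density is unknown, and trying $\log n$ densities at $k$ bits each costs $k\log n$ bits. Such dichotomies and searches over densities appear in \cite{LRTV,MZ,GKM,LV}, and the decomposition into blocks is in the spirit of \cite{KNP}.

We lower the density by a factor $R=k^{\Omega(1)}$ at a time, which takes only $O(\log n/\log k)$ steps for $k=O(\log n)$. The price is that we stop at a program with up to $k\cdot\poly(R)$ breaks, and fooling it takes more than $O(k)$ random bits. We draw these bits from one long source, shared by all steps, using an extractor with an $O(k)$-bit seed. This way of recycling randomness is due to Nisan and Zuckerman \cite{NZ}, and Armoni \cite{Armoni} used it for a saving of similar shape at large width. In those works, all that leaks about the source is a state of the program. Here the whole restricted program leaks, so we must show that it has a short description.

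This is the main difficulty, and it comes from non-commutativity. Fixing the bits between two blocks can fuse them into one. If this happened on a large scale, the remaining breaks could lie anywhere among $n$ positions, and naming each would cost $\log n$ bits. We show that, by the time few breaks remain, only $2^{O(k^{0.9})}$ of the original blocks still have a free coordinate. To prove this we build \emph{anchors} into the generator: coordinates that stay free regardless of its other choices. Between two anchors the number of breaks never increases. It is unlikely to vanish while it is large, and when it is small, each decrease leaves a break with probability at least $1/2$. A potential function records these facts. The potential is bounded below by a function of few coordinates, so its sum over many intervals is concentrated using $O(k)$ fresh bits per step.

To pass to general width-$3$ programs we use the restrictions of \cite{FK}. This part follows Meka, Reingold, and Tal \cite{MRT}, who build on \cite{BV,SVW}. From them we take the number of colliding layers as a progress measure and the idea of discarding a prefix that the program has probably forgotten. A low-error reduction from ordered width-$3$ programs to width-$6$ permutation programs was given in \cite{DH}. We prove our own version, because we need it for every order and cannot afford to lose a factor of $\log\log n$.

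\subsection{Organization}

Section \ref{sec:prelim} fixes notation and states the tools we cite. Section \ref{sec:perm} constructs and analyses the generator for permutation programs. Section \ref{sec:restr} reduces general programs to programs with few non-permutation layers. Section \ref{sec:prg} combines the two and proves the results above. A standard concentration bound is proved in Appendix \ref{app:conc}.

\section{Preliminaries}\label{sec:prelim}

Logarithms are to base $2$, and $U$ denotes a uniform string. We identify subsets of $[n]$ with their indicator strings. Throughout, $n\ge4$, and $k$ is an integer that is at least $(\log\log n)^3$ and at least a sufficiently large absolute constant. We put $K=k+\lceil\log n\rceil$, so that
\begin{equation}\label{eq:logK}
\log K=O(k^{1/3}).
\end{equation}
Inequalities that hold for all large $k$ are used without comment. We have not tried to optimise constants.

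\subsection{Branching Programs}

A \textbf{layer} $B_i$ is a pair of maps $B_i[0],B_i[1]:[3]\to[3]$, drawn as a bipartite graph with labelled edges. It is \textbf{trivial} if the two maps are equal, and a \textbf{permutation layer} if both are permutations. An ordered width-$3$ program (\textbf{3OBP}) is a sequence $B=B_1\circ\cdots\circ B_n$ of layers. On input $x$ it computes the map $B[x]:[3]\to[3]$ obtained by applying $B_1[x_1]$, then $B_2[x_2]$, and so on. It accepts if $B[x]$ sends a designated start state into a designated set. We write $B_I$ or $B_{u\cdots v}$ for the subprogram on an interval $I=\{u,\dots,v\}$. A \textbf{permutation 3OBP} has only permutation layers.

An unordered program is a 3OBP applied to a permutation of the input bits. Our generators combine their ingredients coordinate by coordinate, and every property of the ingredients that we use is preserved when the coordinates are permuted. It therefore suffices to analyse 3OBPs.

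For $z\in\zo^n$ and $T\subseteq[n]$, the \textbf{restriction} $B|_{z,T}$ is the 3OBP with
$$B|_{z,T}[x]=B[z\oplus(T\wedge x)].$$
Layers outside $T$ become trivial. A layer in $T$ is unchanged, except that its two labels may be exchanged.

\subsection{Distances and Norms}

Let $\Delta(B,X)$ be the statistical distance between the random maps $B[X]$ and $B[U]$. It bounds the error for every choice of start state and accepting set.

Let $\rho$ be the two-dimensional orthogonal representation of $S_3$, in which the $3$-cycles are rotations by $120^\circ$ and the transpositions are reflections. Matrices act on row vectors, and $\norm{\cdot}$ is the operator norm. Write $\chi_s(x)=(-1)^{\sum_{i\in s}x_i}$. A \textbf{signed test} is a function
$$F(x)=\chi_s(x)\,\rho(P[x]),$$
where $P$ is a permutation 3OBP and $s\subseteq[n]$.

\subsection{Small-Bias Distributions}

A random string $X$ is \textbf{$\delta$-biased} if $|\E\chi_s(X)|\le\delta$ for all $s\ne\emptyset$. In that case, the joint distribution of any $m$ parities of $X$ is within statistical distance $2^m\delta$ of their distribution under $U$. A string is \textbf{$\delta$-almost $d$-wise uniform} if any $d$ or fewer of its bits are within statistical distance $\delta$ of uniform. For strings of length $n$, such distributions can be sampled explicitly from $O(\log(n/\delta))$ and $O(d+\log(1/\delta)+\log\log n)$ bits respectively \cite{NN,AGHP}.

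We use the one-step lemma of Forbes and Kelley, with the Fourier bound of \cite{CHRT} substituted in.

\begin{lemma}[{\cite[Lemma 7.2]{FK}, \cite{CHRT}}]\label{lem:FK}
For every $w$ there is a constant $C$ with the following property. Let $f:\zo^n\to\zo$ be computed by an oblivious, read-once program of width $w$. Let $D$ be $\delta$-biased and let $T$ be $\gamma$-almost $d$-wise uniform, with $D,T,U$ independent. Then
$$|\E f(D\oplus(T\wedge U))-\E f(U)|\le Cn\left(\sqrt\delta\,(C\log n)^{wd}+2^{-d/2}+\sqrt\gamma\right).$$
\end{lemma}

\subsection{Extractors}

Guruswami, Umans, and Vadhan \cite{GUV} construct, for all $N\ge2m$ and $\gamma>0$, an explicit map $\Ext:\zo^N\times\zo^{O(\log(N/\gamma))}\to\zo^m$ whose output is $\gamma$-close to uniform whenever the first argument has min-entropy at least $2m$ and the second is uniform and independent of it. We use it as in \cite{NZ}.

\begin{lemma}\label{lem:ext}
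Let $\alpha,m$ be positive integers and $N=2m+\alpha+k+1$. There is an explicit map $\Ext:\zo^N\times\zo^{O(k+\log N)}\to\zo^m$ such that the following holds for independent uniform $\sigma$ and $y$. If a function $f$ on $\zo^N$ takes at most $2^\alpha$ values, then $(f(\sigma),\Ext(\sigma,y))$ is $2^{-k}$-close to $(f(\sigma),U)$.
\end{lemma}
\begin{proof}
Take $\gamma=2^{-k-1}$. The fibres of $f$ with fewer than $2^{2m}$ elements cover at most a $2^{-k-1}$ fraction of $\zo^N$. On every other fibre, $\sigma$ has min-entropy at least $2m$.
\end{proof}

\section{Analysis of Width-3 Permutation Programs}\label{sec:perm}

This section proves the following theorem, from which our other results are derived.

\begin{theorem}\label{thm:core}
There is an explicit generator with seed length $O(Kk/\log k)$ whose output $X\in\zo^n$ satisfies $\norm{\E F(X)-\E F(U)}\le2^{-k/2}$ for every signed test $F$.
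\end{theorem}

After describing the structure of permutation programs and the generator, we give the proof in two parts. The first shows that some step of the generator leaves a program that still mixes and has a short description. The second shows that the shared source fools this program.

\subsection{Blocks and Breaks}

Let $P$ be a permutation 3OBP. An edge is \textbf{double} if it carries both labels. A trivial layer has three double edges. A nontrivial layer has one or none, and we call it a \textbf{swap} if it has one. The two permutations of a swap differ by a transposition. A subprogram is \textbf{rigid} if some path through it consists of double edges. We will use this observation twice:
\begin{itemize}
\item[$(*)$] In a subprogram that is not rigid, no start state reaches any given final state with probability more than $1/2$ on a uniform input.
\end{itemize}
To see this, follow double edges from the start state until there is none, say at layer $i$. The two values of $x_i$ lead to different states, and the later layers keep these states apart.

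Let $u<v$ be nontrivial layers with only trivial layers between them. They form a \textbf{break} if $P_{u\cdots v}$ is not rigid. Cutting the list of nontrivial layers at every break divides it into \textbf{blocks}. Let $r(P)$ be the number of breaks. Exchanging the two labels of a layer changes neither blocks nor breaks. Taking every other break gives $\lceil r(P)/2\rceil$ breaks with no layer in common.

\begin{lemma}\label{lem:blocks}
Let $P$ be a permutation 3OBP, $r=r(P)$, and $P'=P|_{z,T}$.
\begin{itemize}
\item[(a)] $P[x]$ is a product of $r+1$ permutations, the $i$th of which is determined by the parity of $x$ on the $i$th block. (If all layers are trivial, we count one empty block.)
\item[(b)] $\norm{\E\chi_s(U)\rho(P[U])}\le c^r$ for every $s$, where $c<1$ is an absolute constant.
\item[(c)] Two layers of $T$ from the same block of $P$ lie in the same block of $P'$. Two layers of $T$ from adjacent blocks of $P$ lie in different blocks of $P'$.
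\item[(d)] Suppose $r\ge1$ and $T$ contains the first and last nontrivial layers of $P$. Then $r(P')\ge1$ with probability at least $1/2$ over a uniform $z$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) The claim is clear for a block with one layer. A longer block consists of swaps, and their double edges lie on a single path of double edges. The subprogram spanned by the block therefore takes only two values, which have opposite signs. Flipping the bit of any swap flips the sign, so the value is determined by the parity. Trivial layers between blocks can be absorbed into a neighbouring factor.

(b) The expectation is a product over the layers of matrices of norm at most $1$. Group together the factors from $u$ to $v$ for each of $\lceil r/2\rceil$ disjoint breaks $(u,v)$. Each group is either zero or an average of four matrices $\pm\rho(\pi)$, where $\pi$ runs over the values of $P_{u\cdots v}$. Suppose such an average had norm $1$. Then all four matrices would agree on some unit vector, which would be an eigenvector of $\rho(\pi)\rho(\pi')^{-1}$ for all values $\pi,\pi'$. The elements of $S_3$ with a given real eigenvector form a subgroup without $3$-cycles, so they fix a common state. All values of $P_{u\cdots v}$ would agree on that state, contradicting $(*)$. Only finitely many averages are possible, so each has norm at most $c^2$ for some constant $c<1$.

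(c) Double edges remain double under restriction, which gives the first claim. For the second, suppose $u<v$ come from adjacent blocks of $P$ and lie in one block of $P'$. Then both are swaps, and on input $z$ some path of $P$ uses both of their double edges. Going forward from $u$, this path follows the double edges of the block of $u$. Going backward from $v$, it follows those of the block of $v$, since layers are injective. It is thus a path of double edges across the break between the two blocks, a contradiction.

(d) Let $u<v$ be the first and last nontrivial layers. If $r(P')=0$, then both are swaps, and on input $z$ the path through the double edge of $u$ also uses that of $v$. As $P_{u\cdots v}$ contains a break, it is not rigid. By $(*)$, this event has probability at most $1/2$.
\end{proof}

Part (c) has three consequences. First, $r(P')\le r$. Second, when $r\ge1$, equality holds exactly when every block meets $T$. Third, a break with both layers in $T$ is a break of $P'$.

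\subsection{The Construction}

Let $R$ be the largest power of two that is at most $k^{1/300}$, and set
$$J=\lceil2K/\log R\rceil,\qquad r^*=kR^{15}\le k^{1.05}.$$
Let $\Bias$ generate a $2^{-(r^*+k+2)}$-biased string of length $n$ from $O(r^*+\log n)$ bits. Let $\Ext$ be given by Lemma \ref{lem:ext} with $\alpha=\lceil k^{1.96}\rceil$ and with output length equal to the seed length of $\Bias$.

\begin{quote}
\begin{center}\textbf{Algorithm for Theorem \ref{thm:core}.}\end{center}
\begin{itemize}
\item[1.] Sample a uniform source $\sigma$ for $\Ext$. Set $A_0=T_0=[n]$.
\item[2.] For $j=0,\dots,J$, using independent randomness each time:
\begin{itemize}
\item[(a)] Sample a $2^{-3k}$-almost $k$-wise uniform string with $\log R+1$ bits for each $i\in[n]$. Put $i$ in the set $H_j$ if its first $\log R$ bits are all $1$. Let its last bit be the $i$th bit of the string $V_j$.
\item[(b)] Sample a set $Q_j$ independently, in the same way as $H_j$.
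\item[(c)] Sample a uniform seed $y_j$ and set $Y_j=\Bias(\Ext(\sigma,y_j))$.
\item[(d)] Set $A_{j+1}=A_j\cap Q_j$ and $T_{j+1}=A_{j+1}\cup(T_j\cap H_j)$.
\end{itemize}
\item[3.] Output $X=\bigoplus_{j=0}^J T_j\wedge(V_j\oplus Y_j)$.
\end{itemize}
\end{quote}

The source has $O(k^{1.96}+\log n)$ bits, and each step uses $O(k)$ more, because $\log\log n\le k$. The seed length is therefore $O(k^{1.96}+\log n+Jk)=O(Kk/\log k)$.

We have $A_j\subseteq T_j$ and $T_{j+1}\subseteq T_j$. The coordinates in $T_j$ are \textbf{free} at time $j$, and those in $A_j$ are the \textbf{anchors}. These sets do not depend on $\sigma$ or on any $y_i$.

Fix a signed test $F=\chi_s\,\rho(P)$ for the rest of the section. Define $P^{(0)}=P$ and
$$P^{(j+1)}=P^{(j)}|_{V_j\oplus Y_j,\,T_{j+1}}.$$
Equivalently, $P^{(j)}=P|_{X_{<j},T_j}$ where $X_{<j}=\bigoplus_{i<j}T_i\wedge(V_i\oplus Y_i)$. Let $r_j=r(P^{(j)})$, and let $M_j$ be the number of blocks of the original program $P$ that meet $T_j$. Both sequences are non-increasing.

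The analysis uses four more parameters:
$$b=\lceil k^{0.4}\rceil,\qquad t=2^{\lceil2k^{0.9}\rceil},\qquad\theta=2^{-2b},\qquad\eta=2b\,e^{-b/(2R^2)}.$$
By \eqref{eq:logK} we have $JR=2^{O(k^{1/3})}$, and hence
\begin{equation}\label{eq:par}
JR\theta\le2^{-b}/4,\qquad J\eta\le1/4,\qquad 20(J+1)R\le t,\qquad r^*<2^{-b-1}t.
\end{equation}

The two parts of the proof are as follows.

\begin{proposition}\label{prop:part1}
Suppose $r(P)>r^*$. Let $\cE_j$ be the event that $j$ is the least index with $r_j\le r^*$ and that, in addition, $r_j\ge kR$ and $M_j\le t^3$. With probability $1-O(J2^{-k})$, one of $\cE_1,\dots,\cE_J$ occurs.
\end{proposition}

\begin{proposition}\label{prop:part2}
Fix $0\le j\le J$. Let $\cE$ be an event that does not depend on $y_j$ and on which $r_j\le r^*$ and $M_j\le t^3$. Let $X^{[j]}$ be the output of the algorithm when $Y_j$ is replaced by an independent uniform string. Then
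$$\norm{\E[\one_\cE F(X)]-\E[\one_\cE F(X^{[j]})]}\le4\cdot2^{-k}.$$
\end{proposition}

We first show that they imply the theorem.

\begin{proof}[Proof of Theorem \ref{thm:core}]
If $r(P)\le r^*$, apply Proposition \ref{prop:part2} with $j=0$ and the certain event. This is allowed because $M_0\le r^*+1\le t^3$. Since $T_0=[n]$, the string $X^{[0]}$ is uniform, and we are done.

Now let $r(P)>r^*$. Lemma \ref{lem:blocks}(b) gives $\norm{\E F(U)}\le c^{r^*}\le2^{-k}$. The events $\cE_j$ are disjoint, and $\cE_j$ does not depend on $y_j$. Fix all seeds other than $y_j$ so that $\cE_j$ holds. Then $X^{[j]}=z\oplus(T_j\wedge U)$, where $z$ agrees with $X_{<j}$ outside $T_j$. The program $P|_{z,T_j}$ differs from $P^{(j)}$ only by exchanges of labels, so it has at least $kR$ breaks. By Lemma \ref{lem:blocks}(b), the conditional expectation of $F(X^{[j]})$ has norm at most $c^{kR}\le2^{-k}$. Proposition \ref{prop:part2} now gives $\norm{\E[\one_{\cE_j}F(X)]}\le5\cdot2^{-k}$. Summing over $j$ and using Proposition \ref{prop:part1}, we get $\norm{\E F(X)}=O(J2^{-k})$. The total error is $O(J2^{-k})\le2^{-k/2}$.
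\end{proof}

\subsection{Part 1 -- Survival of Breaks}

Proposition \ref{prop:part1} is the conjunction of the next two lemmas.

\begin{lemma}\label{lem:gradual}
Except with probability $(J+1)2^{-k}$, we have $r_J=0$, and every $j<J$ with $r_j>r^*$ has $r_{j+1}\ge kR$.
\end{lemma}

\begin{lemma}\label{lem:short}
Except with probability $O(J2^{-k})$, every $j\le J$ with $r_j\le r^*$ has $M_j\le t^3$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:gradual}]
A coordinate of $T_J$ must lie in $H_j\cup Q_j$ for all $j<J$. This has probability at most $(3/R)^J\le R^{-J/2}\le2^{-K}$. So $T_J$ is empty, and $r_J=0$, except with probability $2^{-k}$.

Next fix $\sigma$ and the steps before $j$, and suppose $r_j>r^*$. Choose $m=r^*/2$ disjoint breaks of $P^{(j)}$. Each one that lies inside $H_j$ is a break of $P^{(j+1)}$. This event depends on $2\log R$ bits and has probability $R^{-2}$ when they are uniform. Apply Lemma \ref{lem:conc} with $\vartheta=1/(2R^2)$, taking for $q$ the largest even integer that is at most $k/(2\log R)$. Then $q\ge k/(4\log R)$ and $q/(\vartheta^2m)\le8R^{-11}\le R^{-10}$. So at least $m/(2R^2)\ge kR$ of the chosen breaks survive, except with probability
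$$R^{-5q}+2\cdot2^{-3k}R^{3q}\le2^{-5k/4}+2^{1-3k/2}\le2^{-k}.\qedhere$$
\end{proof}

The proof of Lemma \ref{lem:short} has three steps. We count free coordinates, then analyse a single interval between two anchors, and finally add up over many intervals. The first and third steps use the following case of Lemma \ref{lem:conc}.

\begin{lemma}\label{lem:many}
Let $\xi$ be $2^{-3k}$-almost $k$-wise uniform. Let $Z_1,\dots,Z_m$ be $[0,1]$-valued functions of disjoint sets of at most $k^{0.85}$ bits each, and let $\mu=\sum_a\E Z_a(U)$. Then $|\sum_aZ_a(\xi)-\mu|\le\theta\max\{m,t\}$ except with probability $2^{-k}$.
\end{lemma}
\begin{proof}
By adding zero functions we may assume $m\ge t$. Use Lemma \ref{lem:conc} with $\vartheta=\theta$ and $q=2\lceil k^{0.1}\rceil$. We have $qk^{0.85}\le k$, $q/(\theta^2m)\le2^{-1.5k^{0.9}}$, and $\theta^{-q}=2^{O(\sqrt k)}$. The failure probability is at most $2^{-1.5k}+2^{-2k}$.
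\end{proof}

\subsubsection*{Step 1.}

\begin{lemma}\label{lem:count}
Fix $j_0\le J$ and $W\subseteq[n]$ with $|W|\ge tR^{j_0}$. Except with probability $2J2^{-k}$,
$$W\cap A_{j_0}\ne\emptyset\qquad\text{and}\qquad|W\cap T_{j_0}|\le2(J+1)|W|R^{-j_0}.$$
\end{lemma}
\begin{proof}
Apply Lemma \ref{lem:many} to $Q_j$ and to $H_j$, conditioned on the earlier steps. Except with probability $2J2^{-k}$, for all $j<j_0$,
\begin{align*}
\bigl||W\cap A_{j+1}|-|W\cap A_j|/R\bigr|&\le\theta\max\{|W\cap A_j|,t\},\\
|W\cap T_j\cap H_j|-|W\cap T_j|/R&\le\theta\max\{|W\cap T_j|,t\}.
\end{align*}
Put $u_j=|W|R^{-j}$ and $\beta=R\theta$. By \eqref{eq:par}, $(1-\beta)^J\ge1/2$ and $(1+\beta)^J\le2$. We claim that for $j\le j_0$,
$$(1-\beta)^ju_j\le|W\cap A_j|\le(1+\beta)^ju_j\qquad\text{and}\qquad|W\cap T_j|\le(j+1)(1+\beta)^ju_j.$$
This is clear for $j=0$. If it holds for some $j<j_0$, then $|W\cap T_j|\ge|W\cap A_j|\ge u_j/2\ge t$, so both maxima equal their first argument. The bounds for $A_{j+1}$ follow at once. The bound for $T_{j+1}$ follows from $|W\cap T_{j+1}|\le|W\cap A_{j+1}|+|W\cap T_j\cap H_j|$. Now take $j=j_0$.
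\end{proof}

\subsubsection*{Step 2.}

Define the \textbf{potential} of an interval with $r$ breaks by $\phi(0)=0$ and
$$\phi(r)=2^{-\min\{r,b\}}\qquad(r\ge1).$$
For $r\le b$, the potential at least doubles when $r$ decreases without reaching zero. This pays for the risk that it does reach zero.

\begin{lemma}\label{lem:local}
Let $\tilde P$ be a permutation 3OBP whose first and last layers are nontrivial and belong to a set $A$. For a set $H$ and a string $V$, write $P'=\tilde P|_{V,A\cup H}$. There is a function $Z(H,V)$, depending on at most $2b^2$ coordinates of $H$ and $V$, such that:
\begin{itemize}
\item[(i)] $0\le Z(H,V)\le\phi(r(P'))$ for all $H$ and $V$;
\item[(ii)] $\E Z\ge(1-\eta)\phi(r(\tilde P))$ when $V$ is uniform and $H$ independently contains each coordinate with probability $1/R$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $r=r(\tilde P)$. If $r=0$, take $Z=0$.

If $r>b$, choose $\lceil b/2\rceil$ disjoint breaks. Let $Z=2^{-b}$ if one of them lies inside $H$, and $Z=0$ otherwise. In the former case $r(P')\ge1$, which gives (i). The latter case has probability at most $(1-R^{-2})^{b/2}\le\eta$, which gives (ii).

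Now let $1\le r\le b$. Call a nontrivial layer a \emph{survivor} if it lies in $A\cup H$. Give each break $(u,v)$ two \emph{windows}: the last $b$ nontrivial layers up to and including $u$, and the first $b$ nontrivial layers from $v$ onwards. A window may be cut short by an end of the program, and then it contains a layer of $A$. Let $\mathcal G$ be the event that every window contains a survivor, so $\pr[\mathcal G]\ge1-2b(1-1/R)^b\ge1-\eta$. Define
$$Z=\one_{\mathcal G}\cdot\phi(r(P')).$$
Property (i) is immediate.

We check that $Z$ depends only on the coordinates in the windows, of which there are at most $2b^2$. This is clear for $\mathcal G$. By Lemma \ref{lem:blocks}(c), any break $(u',v')$ of $P'$ encloses a break $(u,v)$ of $\tilde P$. Then $u'$ is the last survivor up to $u$, and $v'$ is the first survivor from $v$ onwards. On $\mathcal G$, all nontrivial layers from $u'$ to $v'$ lie in the two windows of $(u,v)$. So the windows determine all these candidate pairs $(u',v')$, and also which of them are breaks.

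For (ii), fix any $H$ for which $\mathcal G$ holds. If every block contains a survivor, then $r(P')=r$ for all $V$. Otherwise $r(P')\le r-1$ for all $V$, and by Lemma \ref{lem:blocks}(d) we have $r(P')\ge1$ with probability at least $1/2$. In that event $\phi(r(P'))\ge2\phi(r)$. In both cases $\E_V Z\ge\phi(r)$. Averaging over $H$ gives (ii).
\end{proof}

\subsubsection*{Step 3.}

\begin{proof}[Proof of Lemma \ref{lem:short}]
If $P$ has at most $t^3$ blocks there is nothing to prove, so assume $r(P)\ge t^3$. We will find an index $j_0$, depending only on $P$, such that
\begin{equation}\label{eq:goal}
M_{j_0}\le t^3\qquad\text{and}\qquad r_{j_0}>r^*
\end{equation}
except with probability $O(J2^{-k})$. The lemma follows because both sequences are non-increasing.

\emph{Choice of $j_0$.} Cut the list of nontrivial layers of $P$ into consecutive \emph{$j$-cells} of $tR^j$ layers each; the last may be shorter. Mark a cell if it contains the first layer of a break, and let $N_j$ be the number of marked $j$-cells. Then $N_0\ge t^2$ and $N_{j+1}\ge N_j/R$. Also $N_J\le1$, because $R^J\ge n$. Let $j_0<J$ be the largest index with $N_{j_0}\ge7t$, and put $N=N_{j_0}$. Thus $7t\le N<7Rt$. From now on, cells are $j_0$-cells.

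\emph{Few blocks meet $T_{j_0}$.} Let $W$ be the union of the marked cells, so $tR^{j_0}\le|W|\le NtR^{j_0}$. Every block but the last ends in a marked cell. For each marked cell, at most one block ends in it without being contained in it. Hence all but $N+1$ blocks are contained in $W$. By Lemma \ref{lem:count} and \eqref{eq:par}, except with probability $2J2^{-k}$,
$$M_{j_0}\le|W\cap T_{j_0}|+N+1\le2(J+1)Nt+N+1\le t^3.$$

\emph{Many intervals have anchors.} Ignore the first cell and the last two, and take every third marked cell among the rest. This gives $2t$ disjoint triples of consecutive full cells, each with a marked cell in the middle. By Lemma \ref{lem:count}, $A_{j_0}$ misses an outer cell of a given triple with probability at most $4J2^{-k}$. By Markov's inequality, except with probability $8J2^{-k}$, at least $t$ triples have an element of $A_{j_0}$ in both outer cells.

This event depends only on the sets $Q_j$. Fix these sets so that it holds, and fix $\sigma$ and all $y_j$ as well. We obtain disjoint intervals $I_1,\dots,I_t$, each of which contains a break of $P$ and begins and ends with a nontrivial layer in $A_{j_0}$. The pairs $(H_j,V_j)$ are still independent and have their original distribution.

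\emph{Many breaks survive.} Let
$$\Phi_j=\sum_{a=1}^t\phi\bigl(r(P^{(j)}_{I_a})\bigr),\qquad\text{so that}\qquad\Phi_0\ge2^{-b}t.$$
Let $j<j_0$ and fix $(H_i,V_i)$ for all $i<j$. Every nontrivial layer of $P^{(j)}$ is in $T_j$, so it stays free exactly when it is in $A_{j+1}\cup H_j$. The endpoints of $I_a$ belong to $A_{j+1}$. Let $Z_a(H_j,V_j)$ be given by Lemma \ref{lem:local}, where $A=A_{j+1}$ and $\tilde P$ is $P^{(j)}_{I_a}$ with its labels exchanged according to $Y_j$. The program $P'$ of that lemma is then $P^{(j+1)}_{I_a}$.

The functions $Z_a$ depend on disjoint sets of at most $2b^2(\log R+1)\le k^{0.85}$ bits of the string sampled in step 2(a). By Lemmas \ref{lem:local} and \ref{lem:many}, except with probability $2^{-k}$,
$$\Phi_{j+1}\ge\sum_aZ_a\ge(1-\eta)\Phi_j-\theta t.$$
If this holds for every $j<j_0$, then \eqref{eq:par} gives
$$\Phi_{j_0}\ge(1-J\eta)2^{-b}t-J\theta t\ge2^{-b-1}t>r^*.$$
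Since $\phi(r)\le r$ and the intervals are disjoint, $r_{j_0}\ge\Phi_{j_0}$. This proves \eqref{eq:goal}.
\end{proof}

\subsection{Part 2 -- Recycling the Source}

\begin{proof}[Proof of Proposition \ref{prop:part2}]
Fix all seeds except $\sigma$ and $y_j$. This fixes all the sets $T_i$, and hence $M_j$. We may assume $M_j\le t^3$, as otherwise $\cE$ cannot occur. We can write
$$X=z(\sigma)\oplus(T_j\wedge Y_j),$$
where $z(\sigma)$ does not depend on $y_j$ and agrees with $X_{<j}$ outside $T_j$. For each $\sigma$, define a matrix-valued function of $x$ by
$$F_\sigma(x)=\one_\cE\cdot F(z(\sigma)\oplus(T_j\wedge x))=\one_\cE\cdot\chi_s(z(\sigma))\,\chi_{s\cap T_j}(x)\,\rho\bigl(P|_{z(\sigma),T_j}[x]\bigr).$$
We must compare $\E F_\sigma(Y_j)$ with $\E F_\sigma(U)$.

We count the functions that occur as $F_\sigma$. Outside $\cE$ the function is zero. On $\cE$, the program $P|_{z(\sigma),T_j}$ has the same blocks as $P^{(j)}$, and there are at most $r^*+1$ of them. By Lemma \ref{lem:blocks}(c), each is the intersection of $T_j$ with a run of consecutive blocks of $P$. Only $M_j\le t^3$ blocks of $P$ meet $T_j$, so there are at most $t^3$ choices for where each run ends. By Lemma \ref{lem:blocks}(a), $F_\sigma$ is determined by the number of runs, their ends, two permutations for each run, and the sign $\chi_s(z(\sigma))$. The number of possible functions is at most
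$$1+2(r^*+1)(36t^3)^{r^*+1}=2^{O(k^{1.95})}\le2^\alpha.$$

Lemma \ref{lem:ext} therefore applies to the map $\sigma\mapsto F_\sigma$. As $\norm{F_\sigma(x)}\le1$ for all $x$,
$$\norm{\E F_\sigma(\Bias(\Ext(\sigma,y_j)))-\E F_\sigma(\Bias(U))}\le2\cdot2^{-k}.$$
Each $F_\sigma$ is a function of at most $r^*+2$ parities of $x$. By the choice of $\Bias$, replacing $\Bias(U)$ with a uniform string changes its expectation by at most $2\cdot2^{-k}$. Averaging over the fixed seeds completes the proof.
\end{proof}

\section{Pseudorandom Restrictions}\label{sec:restr}

We now return to general 3OBPs and prove the following reduction.

\begin{proposition}\label{prop:reduce}
There is an explicit random pair $(D,T)$, sampled from $O(K\log K\log\log n)$ bits, with the following property. Let $X'$ be independent of $(D,T)$, and suppose $\Delta(B,X')\le\gamma$ for every 3OBP $B$ with at most $10k$ non-permutation layers. Then every 3OBP $B$ satisfies
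$$\Delta(B,D\oplus(T\wedge X'))\le\gamma+O(\log K)\cdot2^{-k}.$$
\end{proposition}

A non-permutation layer is \textbf{colliding} if it is nontrivial, and a \textbf{bottleneck} if it is trivial. Cutting a program just after every bottleneck divides it into \textbf{pieces}; the last piece may be empty. All pieces but the first and last are \textbf{inner}. The \textbf{weight} of a piece is its number of colliding layers. Let $\exc_\ell(B)$ be the total weight of the pieces of weight more than $\ell$. In particular, $\exc_0(B)$ is the number of colliding layers. A restriction can only subdivide pieces, and it creates no colliding layers.

The first lemma lets us assume that there are few light pieces.

\begin{lemma}\label{lem:prune}
For every 3OBP $B$ and integer $\ell\ge0$, there is a 3OBP $B'$ of the same length such that $\exc_\ell(B')\le\exc_\ell(B)$, at most $8^{\ell+1}k$ inner pieces of $B'$ have weight at most $\ell$, and $\Delta(B,X)\le\Delta(B',X)+2^{-k}$ for every $X$.
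\end{lemma}
\begin{proof}
For each bottleneck, choose a pair of states containing its image. Every inner piece then maps an \emph{entry pair} into an \emph{exit pair}. Call the piece \emph{merging} if some input sends both entry states to the same state.

\emph{Removing pieces that are not merging.} Consider such a piece, with layers numbered from $1$. Let $\Gamma_i$ be the graph whose edges are the images of the entry pair after $i$ layers, over all inputs. Both maps of layer $i$ send edges of $\Gamma_{i-1}$ to edges of $\Gamma_i$. If $\Gamma_{i-1}$ were a triangle, these maps would be injective and $\Gamma_i$ would be a triangle too. But the last graph is a single edge. So each $\Gamma_i$, without its isolated vertices, is a path with one or two edges.

Fix a proper colouring $\kappa_i$ of each path by $\zo$. It is unique up to exchanging the colours. Composing $\kappa_i$ with either map of layer $i$ gives a proper colouring of $\Gamma_{i-1}$. Hence layer $i$ adds to the colour a bit $e_i(x_i)$ that does not depend on the state, and the piece adds $\bigoplus_ie_i(x_i)$. Permutation layers can do the same. Let layer $i$ exchange the two entry states when $e_i(x_i)=1$, and compose the last layer with a fixed permutation that takes the entry pair to the exit pair and preserves colours.

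This replacement does not change $B[x]$. It removes one bottleneck and joins the piece to its successor, whose weight is unchanged, so $\exc_\ell$ does not increase. Repeating, we may assume that all inner pieces are merging.

\emph{The probability of merging.} In a permutation 3OBP started at a fixed state, every reachable state has probability at least $1/4$ (compare \cite{BRRY}). Indeed, each layer averages two permuted copies of the current distribution. If their supports coincide, the least nonzero probability does not decrease. If not, it at most halves and the support grows, which can happen only twice. The same bound holds for the images of a pair of states, by passing to the third state.

An inner piece of weight at most $\ell$ consists of at most $\ell+1$ runs of permutation layers, at most $\ell$ colliding layers, and a final bottleneck. Fix an input that merges the entry pair. On a uniform input, the image of the pair agrees with its image under the fixed input after every run and every colliding layer with probability at least $4^{-(\ell+1)}2^{-\ell}$. So the piece merges its entry pair with probability at least $8^{-(\ell+1)}$.

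\emph{Discarding a prefix.} Let $N=8^{\ell+1}k$. If at most $N$ inner pieces have weight at most $\ell$, we are done. Otherwise consider the last $N$ of them, and the bottleneck just before the first of these. Obtain $B'$ by replacing every layer before that bottleneck with the identity. The first two conclusions hold. If any of the $N$ pieces merges its entry pair, then $B'[x]$ is a constant map. So $B'[U]$ is constant except with probability $(1-8^{-(\ell+1)})^N\le2^{-k}$. Whenever $B'[x]$ is constant, $B[x]=B'[x]$. Summing over the constant maps $g$, we get
$$1-\Delta(B,X)\ge\sum_g\min\{\pr[B'[X]=g],\,\pr[B'[U]=g]\}\ge1-2^{-k}-\Delta(B',X).\qedhere$$
\end{proof}

A \textbf{round} is a pair $(D,T)$ of independent $(\log n)^{-C'K}$-biased strings, where $C'$ is a large constant. It uses $O(K\log\log n)$ random bits. On any $4K$ coordinates, the pair is within distance $2^{-4K}/3$ of uniform. A program of width $27$ can keep track of the map computed by a 3OBP. So Lemma \ref{lem:FK}, with $w=27$ and $d=4K$, gives $\Delta(B,D\oplus(T\wedge U))\le2^{-k}$ for every 3OBP $B$.

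Applying $a$ independent rounds in succession gives an \textbf{$a$-fold restriction} $(D,T)$, where $T=T_1\cap\dots\cap T_a$ and $D=D_1\oplus(T_1\wedge D_2)\oplus(T_1\wedge T_2\wedge D_3)\oplus\cdots$. Restrictions of 3OBPs are 3OBPs, so for every $X'$ independent of $(D,T)$ the triangle inequality gives
\begin{equation}\label{eq:hybrid}
\Delta(B,D\oplus(T\wedge X'))\le a2^{-k}+\E_{D,T}\,\Delta(B|_{D,T},X').
\end{equation}
Also, for every $I\subseteq[n]$ with $1\le|I|\le4K$,
\begin{equation}\label{eq:alive}
\pr[I\subseteq T]\le\left(\tfrac43\cdot2^{-|I|}\right)^a\le2^{-a|I|/2}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:reduce}]
Let $\cC(\ell,e)$ be the class of 3OBPs with $\exc_\ell\le e$. Say that $\cC$ \emph{reduces to} $\cC'$ \emph{in $a$ rounds} if, for an $a$-fold restriction $(D,T)$ and every independent $X'$,
$$\max_{B\in\cC}\Delta(B,D\oplus(T\wedge X'))\le\max_{B\in\cC'}\Delta(B,X')+(a+2)2^{-k}.$$
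We give three such reductions, each based on \eqref{eq:hybrid}.

\emph{1. The class of all 3OBPs reduces to $\cC(3K,0)$ in one round.} For uniform $(D,T)$, each colliding layer independently becomes a bottleneck with probability at least $1/4$. Take $3K$ layers that are consecutive in the list of colliding layers. In one round, the probability that none becomes a bottleneck is at most $(3/4)^{3K}+2^{-4K}\le2\cdot2^{-K}$. There are at most $n$ such lists. So, except with probability $2\cdot2^{-k}$, every piece of the restricted program has weight at most $3K$.

\emph{2. For $1\le\ell\le3K$, the class $\cC(\ell,e)$ reduces to $\cC(\lfloor\ell/2\rfloor,e+K)$ in $56$ rounds.} By Lemma \ref{lem:prune}, at a cost of $2^{-k}$ we may assume that at most $N=8^{\ell+2}K$ pieces have weight at most $\ell$. Call such a piece \emph{bad} if at least $h=\lfloor\ell/2\rfloor+1$ of its colliding layers lie in $T$. Put $m=\lceil K/\ell\rceil$, so that $hm\le\ell m\le4K$. We have $\binom Nm\le(3N/m)^m\le(3\cdot8^{\ell+2}\ell)^m\le2^{12\ell m}$. By \eqref{eq:alive}, the probability that $m$ pieces are bad is at most
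$$\binom Nm\cdot2^{\ell m}\cdot2^{-28hm}\le2^{13\ell m-14\ell m}\le2^{-K}.$$
Otherwise the bad pieces have total weight at most $(m-1)\ell\le K$. A piece of the restricted program with weight more than $\lfloor\ell/2\rfloor$ lies inside a bad piece or inside a piece of weight more than $\ell$. This gives the claim.

After at most $\log(3K)+1$ applications of the second reduction, we reach a subclass of $\cC(0,K^2)$.

\emph{3. The class $\cC(0,K^2)$ reduces to $\cC(0,k-1)$ in $a=2\lceil\log(2K^2)\rceil$ rounds.} By \eqref{eq:alive}, the probability that $k$ colliding layers lie in $T$ is at most $K^{2k}\,2^{-ak/2}\le2^{-k}$.

Finally, apply Lemma \ref{lem:prune} with $\ell=0$ to a program in $\cC(0,k-1)$. The result has at most $k-1$ colliding layers and at most $8k+(k-1)$ inner pieces, hence at most $9k$ bottlenecks. It thus has at most $10k$ non-permutation layers. So $X'$ has error at most $\gamma+2^{-k}$ on $\cC(0,k-1)$. Let $(D,T)$ be the composition of all $O(\log K)$ rounds. Adding up the errors proves the proposition.
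\end{proof}

\section{The Pseudorandom Generator}\label{sec:prg}

It remains to pass from signed tests to programs with few non-permutation layers.

\begin{lemma}\label{lem:expand}
Suppose $\norm{\E F(X)-\E F(U)}\le\gamma$ for every signed test $F$. Then $\Delta(B,X)\le24^{2m+1}\gamma$ for every 3OBP $B$ with at most $m$ non-permutation layers.
\end{lemma}
\begin{proof}
Cut $B$ into $p\le2m+1$ nonempty intervals, each a run of permutation layers or a single non-permutation layer. Replace each non-permutation layer by a swap, whose value reveals the bit it reads. We get permutation programs $P_1,\dots,P_p$ on consecutive intervals such that $B[x]$ is a function of the tuple $(P_1[x],\dots,P_p[x])$.

Fourier inversion on $S_3$ gives
$$\one[\pi=g]=\frac16\Bigl(1+\sgn(g)\sgn(\pi)+2\sum_{i,j}\rho(g)_{ij}\,\rho(\pi)_{ij}\Bigr).$$
The coefficients here have total absolute value at most $2$, and $\sgn(P_a[x])$ is a parity of $x$ up to sign. So the indicator of any given tuple is a linear combination, with coefficients of total absolute value at most $2^p$, of functions
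\begin{equation}\label{eq:term}
\chi_s(x)\prod_{a\in A}\rho(P_a[x])_{i_aj_a},\qquad A\subseteq[p].
\end{equation}

The product in \eqref{eq:term} is one entry of the matrix product of the $\rho(P_a[x])$, $a\in A$, with a matrix unit inserted between consecutive factors. By Schur orthogonality, the matrix unit $E_{ij}$ equals $\frac13\sum_{g\in S_3}\rho(g)_{ij}\,\rho(g)$, and these coefficients again have total absolute value at most $2$. Expand every matrix unit in this way. Absorb each constant $g$ into an adjacent layer, and use identity layers on the intervals outside $A$. This writes \eqref{eq:term} as a linear combination of entries of signed tests, with coefficients of total absolute value at most $2^p$.

Hence each of the $6^p$ tuples has the same probability under $X$ as under $U$, up to $4^p\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:few}]
Increasing $k$ by a constant if necessary, we may assume that it is large. Let $X'$ be the output of Theorem \ref{thm:core} with $200k$ in place of $k$. The seed length is $O(Kk/\log k)$. By Lemma \ref{lem:expand}, every 3OBP $B$ with at most $10k$ non-permutation layers has $\Delta(B,X')\le24^{20k+1}\cdot2^{-100k}\le2^{-k}$.
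\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $k$ be the least integer that is at least $2\log(1/\eps)$ and meets the conventions of Section \ref{sec:prelim}. Sample $(D,T)$ as in Proposition \ref{prop:reduce}, sample $X'$ independently as in the proof of Theorem \ref{thm:few}, and output
$$D\oplus(T\wedge X').$$
By \eqref{eq:logK}, the error is $O(\log K)\cdot2^{-k}\le2^{-k/2}\le\eps$. Since $\log K\cdot\log\log n=O(k^{2/3})$, the seed length is
$$O(K\log K\log\log n)+O(Kk/\log k)=O(Kk/\log k).$$
If $\log(1/\eps)\ge(\log\log n)^3$, then $k=O(\log(1/\eps))$, and this is within the first term of the stated bound. Otherwise $k=O((\log\log n)^3)$ and $K=O(\log n)$, and it is within the second. All ingredients are computable in polynomial time.\footnote{With the linear-space implementation of the extractor in \cite{KNW}, each output bit can also be computed in space linear in the seed length.}
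\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hsg}]
Doron and Hoza \cite{DH} prove that an explicit generator for ordered width-$w$ programs with error $0.01/n$ and seed length $d$ yields an explicit $\eps$-hitting set generator for ordered width-$(w+1)$ programs with seed length $O(d+\log n\cdot\log(1/\eps))$. Apply this with $w=3$ and Theorem \ref{thm:main}.
\end{proof}

\section{Further Work}

Our seed length is below $\log n\cdot\log(1/\eps)$ only by a factor of $\log\log(1/\eps)$, and $\tO(\log(n/\eps))$ remains open for width $3$. Two features of the construction limit the gain. Every step spends $\Theta(k)$ fresh bits, and the shared source has more than $R$ bits, which keeps $R$ polylogarithmic at error $1/\poly(n)$. A natural test case is a permutation program with $\poly\log n$ blocks, all of the same unknown size.

It would also be interesting to treat permutation programs of every constant width. We used the fact that proper subgroups of $S_3$ that fix a state have order at most two, so that each block is a single parity. In larger groups the blocks can themselves be long non-commutative products, and the counting argument of Proposition \ref{prop:part2} would have to be replaced.

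Finally, Corollary \ref{cor:hsg} gives only a hitting set. We do not know a pseudorandom generator for width $4$ with seed length $o(\log^2 n)$, even for constant error and a known order.

\appendix

\section{Concentration for Limited Independence}\label{app:conc}

The proof below is the usual moment argument, as in \cite{SSS}.

\begin{lemma}\label{lem:conc}
Let $\xi$ be $\delta$-almost $d$-wise uniform. Let $Z_1,\dots,Z_m$ be $[0,1]$-valued functions of disjoint sets of at most $\lambda$ bits each, and let $\mu=\sum_a\E Z_a(U)$. For every $\vartheta>0$ and every even $q\ge2$ with $q\lambda\le d$,
$$\pr\Bigl[\Bigl|\sum_aZ_a(\xi)-\mu\Bigr|\ge\vartheta m\Bigr]\le\left(\frac q{\vartheta^2m}\right)^{q/2}+2\delta\,\vartheta^{-q}.$$
\end{lemma}
\begin{proof}
Let $\bar Z_a=Z_a-\E Z_a(U)$, and let $U'$ be an independent copy of $U$. The differences $Z_a(U)-Z_a(U')$ are independent, symmetric, and bounded by $1$ in absolute value. By the inequalities of Jensen and Khintchine,
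$$\E\Bigl(\sum_a\bar Z_a(U)\Bigr)^q\le\E\Bigl(\sum_a\bigl(Z_a(U)-Z_a(U')\bigr)\Bigr)^q\le(qm)^{q/2}.$$
The power $(\sum_a\bar Z_a)^q$ expands into $m^q$ products, each a $[-1,1]$-valued function of at most $d$ bits. Replacing $U$ by $\xi$ therefore adds at most $2\delta m^q$ to its expectation. Markov's inequality finishes the proof.
\end{proof}

\end{document}
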